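\documentclass[leqno]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{Main}{Theorem}
\newtheorem{MainCor}[Main]{Corollary}
\renewcommand{\theMain}{\Alph{Main}}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Claim}{Claim}[Theorem]
\newcommand{\NN}{\mathbb{N}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Sev}{\operatorname{Sev}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\trdeg}{\operatorname{tr.deg}}

\begin{document}

\title{The Iitaka--Severi problem in positive characteristic}
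\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every positive characteristic, we prove that a fixed variety separably
dominates only finitely many varieties of general type of dimension at most
four, up to birational equivalence. The same holds in every dimension for
targets whose canonical volume is bounded below. Assuming local
uniformization, no restriction on the targets is needed. We also prove
uniform birationality of pluricanonical maps, unconditionally up to
dimension four and under local uniformization in general.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

By a theorem of Kobayashi and Ochiai \cite{KO}, a complex variety has only
finitely many dominant rational maps to a given variety of general type.
Martin-Deschamps and Lewin-M\'en\'egaux \cite{DM} treated separable maps in
positive characteristic, and Iwanari and Moriwaki \cite{IM} treated
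semistable log schemes. The Iitaka--Severi conjecture predicts that
finiteness persists when the target varies. In characteristic zero, Maehara
\cite{Mae} reduced it to the uniform birationality of pluricanonical maps,
which was proved by Hacon--McKernan, Takayama and Tsuji
\cite{HM,Tak,Tsu}. See \cite{BJR} for a recent orbifold version. Both steps
use vanishing or semipositivity theorems that fail in positive
characteristic.

Let $X$ be a variety over an algebraically closed field $k$ of
characteristic $p>0$. Let $\Sev(X)$ be the set of separably dominant rational
maps $X\dashrightarrow Y$, with $Y$ smooth, projective and of general type,
up to birational equivalence of the target. Thus $\Sev(X)$ is a set of
subfields of $k(X)$. We denote by $(\mathrm{LU}_d)$ local uniformization in
dimension at most $d$ over $F$-finite fields of characteristic $p$ (see
Conventions and terminology 4). Our main result is as follows.

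\begin{Main}\label{A}
\begin{enumerate}
\item For every $\epsilon>0$, only finitely many elements of $\Sev(X)$ have
$\vol(K_Y)\geq\epsilon$.
\item Only finitely many elements of $\Sev(X)$ have $\dim Y\leq 4$.
\item If $(\mathrm{LU}_{\dim X-1})$ holds, then $\Sev(X)$ is finite.
\end{enumerate}
\end{Main}

A nef and big Cartier divisor has volume at least one, so we obtain:

\begin{MainCor}
The Iitaka--Severi conjecture for separable maps holds in every characteristic
if $\dim X\leq4$. For arbitrary $X$, it holds for the targets having a smooth
projective model with nef canonical divisor.
\end{MainCor}

Parts (2) and (3) follow from (1) and the next theorem.

\begin{Main}\label{C}
Assume that $n\leq4$, or that $(\mathrm{LU}_{n-1})$ holds. There is an integer
$m(n,p)$ such that $|mK_Y|$ is birational for all $m\geq m(n,p)$ and all smooth
projective $n$-folds $Y$ of general type over algebraically closed fields of
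characteristic $p$. In particular, $\vol(K_Y)\geq m(n,p)^{-n}$.
\end{Main}

Earlier results in this direction concern surfaces \cite{Eke}, varieties
whose Albanese map is separable and generically finite \cite{YZ}, and
Gorenstein minimal threefolds \cite{LZ}.

We do not obtain the full conjecture unconditionally: in dimension at least
five, Theorem \ref{A}(3) and Theorem \ref{C} depend on local uniformization.
Perry and Schreieder \cite{PS} report that an anonymous formal proof of
resolution in every positive characteristic has been released. We have not
examined that proof and do not know whether it allows imperfect ground
fields, so we keep $(\mathrm{LU}_d)$ as a hypothesis. It is used only in
Proposition \ref{limit}. The constant $m(n,p)$ is not effective.

The proof has three parts. First, on a regular variety of general type, a
birational algebra of twisted pluricanonical forms that is stable under the
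Cartier operator has maximal order of growth (Theorem \ref{growth}). This
replaces both semipositivity and invariance of plurigenera. Second, in an
ultraproduct of counterexamples to Theorem \ref{C}, we construct a fibration
whose generic fiber is bounded and whose base is very large (Proposition
\ref{base}). The canonical rings then give an algebra on that fiber which
grows too slowly. Third, we apply the growth theorem to forms of small height
and deduce that subfields of general type are rigid.

Several ideas have well-known sources. The use of the Frobenius trace to
produce sections and positivity follows \cite{MS,Pat}, and Lemma
\ref{roots}(1) resembles the degree estimate in Christol's theorem
\cite{Chr}. That small local positivity produces a fibration goes back, in
characteristic zero, to \cite{EKL,HK}. Claim \ref{inv} is modelled on the
canonical base arguments of model theory. The passage from Theorem \ref{C} to
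a rigidity statement is Maehara's.

\subsection*{Conventions and terminology}

\noindent\textbf{1.}
All fields have characteristic $p$, varieties are integral, and $0\in\NN$.
The letters $q=p^e$ and $Q$ denote powers of $p$. For a subset $U$ of a field
we put $U^{[q]}=\{f^q\mid f\in U\}$. If $L$ is a subfield, $LU$ is the
$L$-span of $U$. For a subspace $U$, the span of the $j$-fold products is
$U^j$.

\smallskip\noindent\textbf{2.}
Let $F$ be an $F$-finite field with $p$-basis $x=(x_1,\dots,x_n)$. Each $f\in F$
is uniquely $\sum_J f_J^qx^J$, with $J\in\{0,\dots,q-1\}^n$. The line
$\omega_F=\wedge^n\Omega_{F/\mathbb F_p}$ is generated by
$dx=dx_1\wedge\dots\wedge dx_n$. The \emph{Cartier operator}
\[
C^e:\omega_F^{1+qa}\to\omega_F^{1+a},\qquad
f\,dx^{1+qa}\mapsto f_{(q-1,\dots,q-1)}\,dx^{1+a},
\]
is independent of $x$ and satisfies $C^e(\eta\,\theta^q)=C^e(\eta)\,\theta$. On a
regular $F$-finite scheme with a divisor $D$, it maps
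$\Gamma(\omega^{1+qa}(qD))$ to $\Gamma(\omega^{1+a}(D))$.

Let $R$ be a regular $F$-finite domain with fraction field $F$ and
$\omega_R=R\sigma$. Then $C(u\sigma)=\sigma$ for some $u\in R$. Since $R$ is
strongly $F$-regular \cite{HH}, for each $g\in F^\times$ there are $e$ and
$h\in R$ with $C^e(gh\sigma)=\sigma$.

\smallskip\noindent\textbf{3.}
Let $F/\kappa$ be finitely generated, and let $U$ be a $\kappa$-subspace of a
one-dimensional $F$-space. We call $U$ \emph{birational} if the ratios of its
elements generate $F$ over $\kappa$. If $0<\dim U<\infty$, then $U$ generates
an invertible sheaf $P_U$ on a suitable normal projective model. We write
invertible sheaves additively and omit pull-backs. If $U$ is also birational,
then $\bigoplus_jH^0(jP_U)$ is finite and birational over $\bigoplus_jU^j$.
Hence there is a \emph{conductor element} $0\neq\gamma\in U^{j_0}$ with
$\gamma H^0(jP_U)\subseteq U^{j+j_0}$ for all $j$.

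\smallskip\noindent\textbf{4.}
Suppose moreover that $\kappa$ is $F$-finite, and let $r=\trdeg(F/\kappa)$. An
\emph{atlas} is a finite set $\UU=\{U_\alpha\}$ of regular affine
$\kappa$-varieties with function field $F$ such that every valuation of
$F/\kappa$ has a center on some $U_\alpha$. It is \emph{of general type} if the
spaces
\[
R_a(\UU)=\textstyle\bigcap_\alpha\Gamma(U_\alpha,\omega^a)\subseteq\omega_F^a
\]
satisfy $\limsup_a\dim_\kappa R_a(\UU)/a^r>0$. The statement $(\mathrm{LU}_d)$
says that an atlas exists whenever $r\leq d$. By quasi-compactness of the space
of valuations, this is the usual local uniformization. It follows from the
existence of proper regular models, so $(\mathrm{LU}_3)$ holds by Cossart and
Piltant \cite{CP}.

\smallskip\noindent\textbf{5.}
We fix a non-principal ultrafilter on $\NN$, to which ``almost all $i$''
refers. A subset of an ultraproduct is \emph{internal} if it is an ultraproduct
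of subsets. We use \L o\'s's theorem freely. All integers, sums and products
are ordinary finite ones.

\section{Frobenius roots of pluricanonical forms}

Let $X$ be a smooth projective $n$-fold of general type over $k$, with $n\geq1$
and function field $K$. Let $M=M(X)$ be the least positive integer for which
there are $s_0,\dots,s_n\in H^0(MK_X)$ such that the $x_j=s_j/s_0$ form a
$p$-basis of $K$. With $D=\operatorname{div}(s_0)$, we put
\[
H_{a,c}=H^0(X,\omega_X^a(cD)),\qquad R_c=H_{0,c},\qquad
S_c=\{f\in K\mid f\,dx\in H_{1,c+n+1}\}.
\]
Multiplication by $s_0^c$ identifies $H_{a,c}$ with $H^0((a+cM)K_X)$. The
Jacobian $s_0^{n+1}dx$ is regular, so $dx\in H_{1,n+1}$ and
$1,x_1,\dots,x_n\in S_1$.

\begin{Lemma}\label{roots}
\begin{enumerate}
\item $R_{cq}\subseteq\sum_Jx^JS_c^{[q]}$ for all $c$ and $q$.
\item $H^0(mK_X)\neq0$ for $m\geq nM+2$, and $|mK_X|$ is birational for
$m\geq(2n+2)M+3$.
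\item If $H^0((1+qa)K_X)$ spans $\omega_K^{1+qa}$ over $K^{pq}$, then $M\leq a+1$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) For $f\in R_{cq}$ we have $f_J\,dx=C^e(fx^{(q-1,\dots,q-1)-J}dx)$, and the
form in parentheses lies in $H_{1,q(c+n+1)}$.

(2) Let $m\geq nM+2$. For large $q$ there is a nonzero regular form $\xi$ of
weight $1+q(m-1)-nqM$. The forms $\xi s_0^{nq}x^J$ are regular and span
$\omega_K^{1+q(m-1)}$ over $K^q$. One of them has nonzero image under $C^e$, so
$H^0(mK_X)\neq0$. By (1), $S_1$ generates $K$. Thus $|(1+(n+2)M)K_X|$ is
birational, and the second assertion follows.

(3) The image under $C^e$ spans $\omega_K^{1+a}$ over $K^p$, so its ratios
contain a $p$-basis.
\end{proof}

\section{Growth of Cartier algebras}

Let $F/\kappa$ be a finitely generated extension of $F$-finite fields with
$r=\trdeg(F/\kappa)\geq1$. A \emph{Cartier algebra} on $F/\kappa$ will mean a
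family of $\kappa$-subspaces $V_{a,c}\subseteq\omega_F^a$ ($a,c\in\NN$) with the
following properties.
\begin{enumerate}
\item[(C1)] $V_{a,c}V_{a',c'}\subseteq V_{a+a',c+c'}$ and $1\in V_{0,1}$.
\item[(C2)] For some $c$, $V_{0,c}$ is birational and $V_{1,c}\neq0$.
\item[(C3)] There are $w\in F^\times$ and $c_1\in\NN$ such that
$C^e(wV_{1+qa,\,qc-c_1})\subseteq V_{1+a,c}$ whenever $qc\geq c_1$.
\end{enumerate}
We put $\tau(V)=\sup\{a/c\mid c>0,\ V_{a,c}\neq0\}$. We say that $F/\kappa$ is
\emph{expanding} if there is $\delta>0$ such that
\[
\liminf_{c\to\infty,\ tc\in\NN}\frac{\dim_\kappa V_{tc,c}}{c^r/r!}\geq(\delta t)^r
\]
for every Cartier algebra $V$ and every rational $t$ with $0<t<\tau(V)$.

\begin{Theorem}\label{growth}
If $F/\kappa$ has an atlas $\UU$ of general type, then it is expanding.
\end{Theorem}

\begin{proof}
After refining $\UU$, we may assume that each $\omega_{U_\alpha}$ is trivial.
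Choose a normal projective model $W$ dominating projective closures of all the
$U_\alpha$. The inverse images of the $U_\alpha$ cover $W$. Repeating some
charts if necessary, we find effective Cartier divisors $B_\alpha$ such that
the sets $W\setminus B_\alpha$ cover $W$ and map to $U_\alpha$.

Let $\sigma_\alpha$ generate $\omega_{U_\alpha}$. Choose
$u_\alpha\in\OO(U_\alpha)$ with $C(u_\alpha\sigma_\alpha)=\sigma_\alpha$, and $l\geq 1$
with $u_\alpha\in H^0((l-1)B_\alpha)$ for all $\alpha$. After a normalized
blow-up, the sheaf
\[
N=\textstyle\sum_\alpha\OO_W(-lB_\alpha)\,\sigma_\alpha\subseteq\omega_F
\]
is invertible. It is big, because $R_a(\UU)\subseteq H^0(aN)$. Choose a very
ample divisor $A$ such that every $A-lB_\alpha$ is very ample, and a rational
$\delta>0$ such that $N-\delta A$ is big. The space
\[
T=\textstyle\sum_\alpha H^0(A-lB_\alpha)\,\sigma_\alpha\subseteq H^0(N+A)
\]
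is base point free.

Now fix $V$ and $t<\tau(V)$. We may assume $c_1\geq1$. For an effective Cartier
divisor $A_0$, intersect $V_{a,c}$ with
$\Gamma(W_{\mathrm{reg}},\omega^a(cA_0))$. If $A_0$ is large enough, the result
is a Cartier algebra for which still $t<\tau$. Thus we may assume that
$V_{a,c}\subseteq H^0((a+c)A_1)\,\theta^a$ for some divisor $A_1$ and some
$\theta\in\omega_F$.

The semigroup $\Sigma=\{(a,c)\mid V_{a,c}\neq0\}$ generates $\mathbb Z^2$.
Hence, if $a/c$ stays in a compact subset of $(0,\tau(V))$ and $c$ is large,
then $(a,c)\in\Sigma$ and $V_{a,c}$ is birational.

\begin{Claim}\label{step}
If $0<a/c<\tau(V)$ and $U=V_{a,c}$ is birational, then
$T\cdot H^0(P_U-A)\subseteq V_{a+1,c}$.
\end{Claim}

We fix $\alpha$ and drop it from the notation. It suffices to show that
$\sigma y\in V_{a+1,c}$ for $0\neq y\in H^0(P_U-lB)$. For some $j$ there is
$0\neq\xi\in V_{1+ja,\,jc-c_1}$. Let $\gamma\in U^{j_0}$ be a conductor element,
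and put
\[
j_1=j+j_0,\qquad g=w\xi\gamma/(\sigma y^{j_1})\in F^\times.
\]
Choose $h\in\OO(U_\alpha)$ and $e_0$ with $C^{e_0}(gh\sigma)=\sigma$. For $e>e_0$
and $i=p^{e_0}+\dots+p^{e-1}\leq q$, we have $C^e(ghu^i\sigma)=\sigma$. Therefore
\[
\sigma y=C^e(ghu^i\sigma y^q)=C^e\bigl(w\xi\gamma\cdot hu^iy^{q-j_1}\bigr).
\]
The function $h$ has poles only along $B$. So
$hu^iy^{q-j_1}\in H^0((q-j_1)P_U)$ for large $q$. The last form in parentheses
then lies in $w\xi U^{q-j}\subseteq wV_{1+qa,\,qc-c_1}$, and (C3) gives the claim.

\medskip
The claim is preserved by extension of scalars. Over a purely transcendental
extension $\kappa'$ of $\kappa$, take independent generic elements $z$ of $T$ and
$z'$ of $H^0(A)$, with divisors $Z$ and $Z'$. They are integral, as are their
pull-backs to all models defined over $\kappa$. Their generic points lie over
the generic point of $W$, so nonzero elements of $F$ are units there. Let
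$d(a,c)=\dim V_{a,c}$. Let $d_Z(a,c)$ and $d_{Z'}(a,c)$ be the dimensions of the
restrictions of $V_{a,c}\otimes\kappa'$ to these generic points.

By (C2), there are $g_0\in F^\times$ and $c_2$ with $g_0H^0(A)\subseteq V_{0,c_2}$.
In the situation of the claim, with $c\geq c_2$, put
\[
G=\{y/z'\mid y\in U\otimes\kappa',\ y|_{Z'}=0\}\subseteq H^0(P_U-A)\otimes\kappa'.
\]
Then $\dim G=d(a,c)-d_{Z'}(a,c)$ and $G\supseteq g_0V_{a,c-c_2}\otimes\kappa'$.
For $0\neq z_1\in T$, the space $zG+z_1G$ lies in $V_{a+1,c}\otimes\kappa'$.
Restricting it to $Z$, we obtain
\begin{equation}\label{count}
d(a+1,c)-d(a,c)\geq d_Z(a,c-c_2)-d_{Z'}(a,c).
\end{equation}

By Proposition \ref{fujita}, the quotients
\[
\frac{d(a,c)}{c^r/r!},\qquad
\frac{d_Z(a,c)}{c^{r-1}/(r-1)!},\qquad
\frac{d_{Z'}(a,c)}{c^{r-1}/(r-1)!}
\]
converge along each rational ray $a/c=s\in(0,\tau(V))$. Call the limits $v(s)$,
$v_Z(s)$ and $v_{Z'}(s)$. The three dimensions do not decrease when an element
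of $\Sigma$ is added to $(a,c)$. Comparing $(a,c)$ with the points
$(1\pm\eta)c\,(s,1)$ on a nearby ray, we see that the limits extend continuously
to $(0,\tau(V))$ and that the convergence is locally uniform in $a/c$.

For $P=P_U$, the Khovanskii--Teissier inequality gives
\[
P^{r-1}\cdot Z-P^{r-1}\cdot Z'=P^{r-1}\cdot N\geq\delta\,P^{r-1}\cdot A
\geq\delta\,(P^r)^{(r-1)/r}.
\]
Thus $v_Z-v_{Z'}\geq\delta v^{(r-1)/r}$, again by Proposition \ref{fujita}.
Summing \eqref{count} over $s_1c\leq a<s_2c$, we get
\[
v(s_2)-v(s_1)\geq r\delta\int_{s_1}^{s_2}v(s)^{(r-1)/r}\,ds
\qquad(0<s_1<s_2<\tau(V)).
\]
Since $v$ is positive and continuous, $v(s)^{1/r}-\delta s$ is non-decreasing.
Hence $v(t)\geq(\delta t)^r$.
\end{proof}

\section{Limits of function fields of general type}

We first show that Cartier algebras can be specialized.

\begin{Lemma}\label{red}
Let $v$ be a valuation of $F$, of any rank, with
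$v(F^\times)=v(\kappa^\times)=\Gamma$. Assume that the residue extension
$\tilde F/\tilde\kappa$ is finitely generated of transcendence degree $r$.
Assume also that $F$ has a $p$-basis $x_1,\dots,x_n,\pi_1,\dots,\pi_l$ such that
$x$ reduces to a $p$-basis of $\tilde F$ and the $v(\pi_j)$ are independent in
$\Gamma/p\Gamma$. Then each Cartier algebra $V$ on $F/\kappa$ gives a Cartier
algebra $\tilde V$ on $\tilde F/\tilde\kappa$ with $\tau(\tilde V)=\tau(V)$ and
$\dim\tilde V_{a,c}\leq\dim V_{a,c}$.
\end{Lemma}

\begin{proof}
Put $\theta=dx\wedge d\log\pi_1\wedge\dots\wedge d\log\pi_l$ and
\[
\tilde V_{a,c}=\{\tilde f\,d\tilde x^{\,a}\mid f\theta^a\in V_{a,c},\ v(f)\geq0\}.
\]
Property (C1) and the inequality of dimensions are clear. Every element of
$F^\times$ becomes a unit after multiplication by an element of
$\kappa^\times$. Hence $V_{a,c}\neq0$ if and only if $\tilde V_{a,c}\neq0$, and we
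may assume that $v(w)=0$. If $y$ lifts a finite set of generators of
$\tilde F/\tilde\kappa$, then $g,gy\in V_{0,c}$ for some $c$ and some unit $g$.
This gives (C2).

Write $f=\sum f_{J,I}^qx^J\pi^I$. By our assumptions, $v(f)$ is the least value of
a term. If $v(f)\geq0$, it follows that
$\tilde f=\sum_J\tilde f_{J,0}^{\,q}\tilde x^J$. Since
$C^e(f\theta^{1+qa})=f_{(q-1,\dots,q-1),0}\,\theta^{1+a}$, reduction commutes with
$C^e$. This gives (C3).
\end{proof}

Note also that a Cartier algebra remains one after an extension of
algebraically closed ground fields, because $C^e$ is $p^{-e}$-linear.

\begin{Proposition}\label{limit}
Let $X_i$ be smooth projective $n$-folds of general type over algebraically
closed fields $k_i$. Let $k_i\subseteq\kappa_i\subseteq K_i=k_i(X_i)$ be fields
with $\trdeg(K_i/\kappa_i)=r\geq1$, and let $\kappa\subseteq\bK$ be their
ultraproducts. Let $y$ be a finite tuple in $\bK$ such that $K_i=\kappa_i(y_i)$
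for almost all $i$ and $F=\kappa(y)$ has transcendence degree $r$ over $\kappa$.
If $r=n$, or if $(\mathrm{LU}_r)$ holds, then $F/\kappa$ is expanding.
\end{Proposition}

\begin{proof}
The ultraproduct of $p$-bases of the $\kappa_i$ is a finite $p$-basis of $\kappa$.
Let $U$ be an affine model of $F/\kappa$. Its equations define affine
$\kappa_i$-schemes $U_i$. For almost all $i$, the scheme $U_i$ is integral by
\cite{vdDS} and has dimension at most $r$ by Noether normalization. Hence it is
a model of $K_i/\kappa_i$. If $U$ is regular, then so are almost all $U_i$, by
the Jacobian criterion that includes the derivations with respect to the
$p$-basis of $\kappa$.

Any finite diagram of models is defined over a finitely generated subring
$B\subseteq\kappa$. We may assume that $B$ is smooth over $\mathbb F_p$ and that
the models are flat over $B$. For almost all $i$, the inclusion $B\to\kappa$
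gives a homomorphism $B\to\kappa_i$. In each case below we fix one such $i$ for
which the preceding assertions hold. Let $b\in\Spec B$ be the resulting point,
$L'$ its residue field, and $L$ the fraction field of $B$.

\medskip
(Case A): $r=n$. Here $\kappa_i=k_i$, and $\kappa$ is algebraically closed. We
choose $U_B$ \'etale over $\mathbb A^n_B$, with coordinates $x$. Take a valuation
ring $O$ of $\kappa$ dominating $B_b$, with residue field $\tilde\kappa$. The
special fiber of $U_O$ is integral. The local ring at its generic point is a
localization of an \'etale algebra over the Gauss valuation ring of
$\kappa(x)$. It is therefore a valuation ring of $F$ with the same value group
as $O$, and Lemma \ref{red} applies with $l=0$.

Over a common algebraically closed extension of $\tilde\kappa$ and $k_i$ over
$L'$, the residue field becomes the function field of $X_i$. An affine cover of
$X_i$ is an atlas of general type. So Theorem \ref{growth} gives the assertion.

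\medskip
(Case B): $F/\kappa$ has an atlas $\UU$. By Theorem \ref{growth}, it suffices to
show that $\UU$ is of general type. We include in the diagram the $U_\alpha$, a
common dense affine open set $U_0$, and a projective model covered by open sets
mapping to the $U_\alpha$. This gives atlases $\UU_{\kappa_i}$, $\UU_{L'}$ and
$\UU_L$, since integrality and regularity descend along field extensions.

For a regular variety $U$ over an $F$-finite field $\lambda$, the conormal
sequence gives a canonical isomorphism
$\omega_U\simeq\omega_{U/\lambda}\otimes\omega_\lambda$. The relative dualizing sheaf
$\omega_{U/\lambda}$ commutes with field extension. Hence
\[
\dim R_a(\UU)=\dim R_a(\UU_L),\qquad
\dim R_a(\UU_{\kappa_i})=\dim R_a(\UU_{L'}).
\]
Forms regular on $X_i$ are regular along every divisorial valuation, so
$H^0(aK_{X_i})\subseteq R_a(\UU_{\kappa_i})$. Thus $\UU_{L'}$ is of general type,
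and its function field $F_{L'}$ is expanding over $L'$.

Let $\pi_1,\dots,\pi_l$ be regular parameters of $B_b$. By flatness, they are also
regular parameters of $U_{0,B}$ at the generic point of the fiber over $b$. The
associated lexicographic valuation of $F_L$ has value group $\mathbb Z^l$ and
residue extension $F_{L'}/L'$. A lifted $p$-basis of $F_{L'}$ together with $\pi$
is $p$-independent. It is a $p$-basis of $F_L$, as we see by comparing
transcendence degrees over $\mathbb F_p$. So Lemma \ref{red} applies.

For sufficiently large effective divisors $D_\alpha$ on $U_{\alpha,L}$, the spaces
\[
V_{a,c}=\textstyle\bigcap_\alpha\Gamma(U_{\alpha,L},\omega^a(cD_\alpha))
\]
form a Cartier algebra on $F_L/L$. On a normal projective model containing all
components of the $D_\alpha$, they lie in $H^0((a+c)A_1)\theta^a$ for a fixed
divisor $A_1$. Filtering by the order along these components and restricting
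leading terms to them, we find a constant $C_0$ with
\[
\dim V_{a,c}-\dim V_{a,c'}\leq C_0(c-c')(a+c)^{r-1}\qquad(0\leq c'\leq c).
\]
Consequently there is $\delta>0$ such that, for rational $0<t<\tau(V)$ and
$0<\eta\leq1$,
\[
\liminf_c\ c^{-r}\dim V_{tc,\lfloor(1-\eta)c\rfloor}
\geq(\delta t)^r/r!-C_0\,\eta\,(t+1)^{r-1}.
\]
If $\tau(V)$ were finite, we could fix a small $\eta$ and let $t$ tend to
$\tau(V)$, obtaining $\tau(V)\geq\tau(V)/(1-\eta)$. Hence $\tau(V)=\infty$. Now take
$\eta=1$ and $t$ large. Since $V_{a,0}=R_a(\UU_L)$, the atlases $\UU_L$ and $\UU$ are
of general type.
\end{proof}

\section{Bounded sets and admissible subfields}

Let $X_i$ be smooth projective $n$-folds of general type over algebraically
closed fields $k_i$, with $M_i=M(X_i)\to\infty$. We apply the notation of \S1 to
each $X_i$. The ultraproducts are denoted by $\bk$, $\bK$, $\bH_{a,c}$, $\bR_c$,
$\bS_c$ and $x$, and we put $\bS=\bS_1$.

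Let $E\subseteq\bK$ be the fraction field of $\bigcup_c\bR_c$. We call $U\subseteq\bK$
\emph{bounded} if $wU\subseteq\bR_c$ for some $c$ and some $0\neq w\in\bR_c$. Finite
subsets of $E$ are bounded, and so are sums, products and $\bk$-spans of
bounded sets.

By Lemma \ref{roots}(2), for each $a\in\NN$ there is $0\neq\zeta_a\in\bH_{-a,n+3}$.
We have
\begin{equation}\label{zeta}
\zeta_a\bH_{a,c}\subseteq\bR_{c+n+3}.
\end{equation}
Using $\zeta_1$ and its powers, we see that $\bS_c$ is bounded and that
$\bH_{a,c}\subseteq E\,dx^a$. By Lemma \ref{roots}(1), $x$ is a $p$-basis of $E$.
By the same lemma, each bounded set lies in $w^{-1}\sum_Jx^J\bS^{[q]}$ for some
$w$ and all large $q$. In particular, $E=\bk(\bS)$.

We call a subfield $L\subseteq E$ \emph{admissible} if $L=\bk(\Lambda)$ for a
bounded internal $\bk$-subspace $\Lambda\ni1$ such that
\[
\bS^{[q_0]}\subseteq e_1\Lambda+\dots+e_\rho\Lambda
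\]
for some $q_0$ and some $e_1,\dots,e_\rho\in E$. For example, $E$ is admissible.
Given $L$, we put $\kappa_i=k_i(\Lambda_i)$ and write $\kappa\supseteq L$ for their
ultraproduct.

\begin{Lemma}\label{adm}
Let $L$ be admissible.
\begin{enumerate}
\item For all large $q$, a bounded set $U$ lies in a finite sum
$\sum_je_j\Lambda^{[q]}$ with $e_j\in E$. If $U\subseteq L$, we can take $e_j\in L$.
Every $L^q$-linear map $L\to L$ preserves bounded sets.
\item $E=L(y)$ for a finite tuple $y$. If $r=\trdeg(E/L)$, then $L$ has a
$p$-basis $u=(u_1,\dots,u_{n-r})$, which is also a $p$-basis of $\kappa$. For
almost all $i$, we have $K_i=\kappa_i(y_i)$ and $\trdeg(K_i/\kappa_i)=r$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) The first assertion follows from the corresponding one for $\bS$. For the
second, apply an $L$-linear projection $E\to L$. The third follows from the
second.

(2) Applying (1) to $\bS$, we find $y$ with $E=L(y)$ and $K_i=\kappa_i(y_i)$. Since
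$[E:E^p]=p^n$, we have $[L:L^p]=p^{n-r}$. The algebraic relations of $y$ over $L$
give $\trdeg(K_i/\kappa_i)\leq r$. On the other hand, $\Lambda\subseteq\kappa^p(u)$
and both sides are internal. Thus $\kappa_i=\kappa_i^p(u_i)$, and
$\trdeg(\kappa_i/k_i)\leq n-r$. Both inequalities must be equalities.
\end{proof}

\begin{Proposition}\label{base}
Let $L$ be admissible with $r=\trdeg(E/L)$ maximal. Then there is a bounded set
$U_0$ such that $L\subseteq L^qU_0$ for every $q$.
\end{Proposition}

\begin{proof}
Put $b=n-r$. If $b=0$, then $L$ is perfect and we take $U_0=\{1\}$. So let $b>0$.
We may assume that $u_1,\dots,u_b\in\Lambda$. Let
$\iota:L\to L[[T_1,\dots,T_b]]$ be the Taylor homomorphism, given by
$\iota(u_j)=u_j+T_j$. It induces isomorphisms
\[
L\otimes_{L^q}L\simeq L[T]/(T_1^q,\dots,T_b^q).
\]
We extend $\iota$ to $L\otimes_{\bk}L$, linearly in the left factor. Let
$\fm=(T_1,\dots,T_b)$, and let $\fb_N$ be the ideal generated by
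$\iota(L\otimes\Lambda)\cap\fm^N$.

\begin{Claim}\label{inv}
$\fb_N$ is $\fm$-primary for every $N\geq1$.
\end{Claim}

Suppose not. Let $\bar L$ be an algebraic closure of $L$, and let
$\fq\subseteq\bar L[[T]]$ be a non-maximal prime containing $\fb_N$. Put
$\mathcal A=\bar L\otimes_{\bk}L$, viewed as an $\bar L$-algebra. Let $\Delta$ be the
kernel of the multiplication $\mathcal A\to\bar L$. We call a prime
$\fp\subseteq\Delta$ \emph{tame} if, on each bounded subset of $L$, the map
\[
y:L\to\mathcal A/\fp,\qquad f\mapsto1\otimes f,
\]
agrees with an $L^q$-linear map $L\to\mathcal A/\fp$ for some $q$. Here $L^q$ acts
on the target through $\bar L$.

The prime $\fp_0=\iota^{-1}(\fq)$ is strictly contained in $\Delta$, since some $T_j$
is not in $\fq$. Let us see that it is tame. The image of $\bar L\otimes\Lambda$ in
$\bar L[[T]]/\fq$ is finite-dimensional. By Lemma \ref{adm}(1), the same holds for
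the span of any bounded subset of $L$. By Krull's intersection theorem, this
span injects into $\bar L[[T]]/(\fq,T_1^q,\dots,T_b^q)$ for large $q$. The map from
$L$ to the latter ring is $L^q$-linear. Composing it with a linear left inverse
of the injection gives the required map.

For tame $\fp$, the fraction field of $\mathcal A/\fp$ is $\bar L(y(\Lambda))$. It is
finitely generated over $\bar L$, and its differentials are spanned by the
$dy(u_j)$. So its transcendence degree is at most $b$. Hence there is a minimal
tame prime $\fp\subseteq\fp_0$.

Let $\Omega\supseteq\bar L$ be an algebraic closure of the fraction field of
$\mathcal A/\fp$, and let $\bar y:\bar L\to\Omega$ be any extension of $y$. Let
$\fp^y\subseteq\Omega\otimes_{\bk}L$ be the ideal generated by $(\bar y\otimes1)(\fp)$.
It is prime, because
\[
(\Omega\otimes_{\bk}L)/\fp^y=\Omega\otimes_{\bar y,\bar L}(\mathcal A/\fp)
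\]
and $\bar L$ is algebraically closed. Using the inclusion $\bar L\subseteq\Omega$, put
$\fp'=\fp^y\cap\mathcal A$. The homomorphism $c\otimes f\mapsto c\,y(f)$ to $\Omega$
kills $\fp^y$, because $\fp\subseteq\Delta$. Its kernel on $\mathcal A$ is $\fp$. Thus
$\fp'\subseteq\fp$.

Moreover, $\fp'$ is tame. Indeed, let $f=\sum_Jf_J^qu^J$ range over a bounded set.
For a suitable $q$ we have $y(f)=\sum_Jf_J^q\,\beta_J$ with fixed
$\beta_J\in\mathcal A/\fp$. Therefore the class of $1\otimes f$ modulo $\fp^y$ is
$\sum_Jy(f_J^q)\otimes\beta_J$. The $f_J^q$ range over a bounded set by Lemma
\ref{adm}(1), and on that set $y$ agrees with an $L^{q'}$-linear map. Hence the
class of $1\otimes f$ is given by an $L^{\max(q,q')}$-linear map. It remains to
compose with an $\bar L$-linear projection onto $\mathcal A/\fp'$. By minimality,
$\fp'=\fp$, that is, $\fp\subseteq\fp^y$.

Choose $s_1,\dots,s_\rho\in\Lambda$ such that the $y(s_j)$ form a basis of
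$\bar L\,y(\Lambda)$. For $s\in\Lambda$, write $y(s)=\sum_j\lambda_j(s)\,y(s_j)$. Both
\[
1\otimes s-\textstyle\sum_j\lambda_j(s)\otimes s_j\quad\text{and}\quad
1\otimes s-\sum_j\bar y(\lambda_j(s))\otimes s_j
\]
lie in $\fp^y$, while the $1\otimes s_j$ are independent over $\Omega$ modulo $\fp^y$.
Thus
\[
\bar y(\lambda_j(s))=\lambda_j(s).
\]
This holds for every extension $\bar y$. So $\lambda_j(s)$ is fixed by
$\operatorname{Aut}(\bar L/L)$, and is purely inseparable over $L$.

By tameness, $\lambda_j(s)=\sum_Jc_{jJ}\,s_J^q$ with fixed $c_{jJ}\in\bar L$, where
$s=\sum_Js_J^qu^J$. Hence one power $q_1$ satisfies $\lambda_j(s)^{q_1}\in L$ for all
$s$ and $j$. Applying an $L$-linear projection $\bar L\to L$, we get
\[
\lambda_j(s)^{q_1}=\textstyle\sum_Jc'_{jJ}\,s_J^{qq_1}\qquad(c'_{jJ}\in L).
\]
By Lemma \ref{adm}, the maps $s\mapsto s_J^q$ are internal and preserve bounded
sets. So $\Lambda_1=\bk+\sum_j\lambda_j(\Lambda)^{[q_1]}$ is a bounded internal
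subspace of $L$.

Since $\fp\subseteq\Delta$, we have $s=\sum_j\lambda_j(s)s_j$. Thus
$\Lambda^{[q_1]}\subseteq\sum_js_j^{q_1}\Lambda_1$, and $L_1=\bk(\Lambda_1)$ is
admissible. By the maximality of $r$, the field $L$ is algebraic over $L_1$. But
$y$ fixes $L_1$, so $y(L)\subseteq\bar L$ and $\fp$ is maximal. This contradicts
$\fp\subsetneq\Delta$, and the claim follows.

\medskip
Now fix $q$ and put $N=2bq$. Choose generators
$g_1,\dots,g_\ell\in\iota(L\otimes\Lambda)\cap\fm^N$ of $\fb_N$, and $N'$ with
$\fm^{N'}\subseteq\fb_N$. For every $j$, the products $g^IT^J$ with $|I|<j$ and
$|J|<N'$ span $L[[T]]/\fm^{Nj}$. They lie in $\iota(L\otimes\Lambda^{j+N'})$. Take
$Q\geq2N'$ and $j=Q-N'$. Then $Nj\geq bqQ$, so
$\fm^{Nj}\subseteq(T_1^{qQ},\dots,T_b^{qQ})$. Hence $\Lambda^Q$ spans $L$ over $L^{qQ}$.

Choose $w$ and $c$ with $\Lambda\subseteq w^{-1}\bR_c$. For $\lambda\in L$, we can write
\[
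\lambda^Q=\textstyle\sum_l\mu_l^{qQ}w^{-Q}f_l\qquad(\mu_l\in L,\ f_l\in\bR_{cQ}).
\]
Expand both sides in the basis $x^J$ of $E$ over $E^Q$ and compare the terms with
$J=0$. By Lemma \ref{roots}(1), $\lambda\in L^q\,(w^{-1}\bS_c)$. The bounded set
$U_0=w^{-1}\bS_c$ does not depend on $q$.
\end{proof}

\section{Uniform birationality}

\begin{proof}[Proof of Theorem \ref{C}]
By Lemma \ref{roots}(2), it suffices to bound $M(Y)$. Suppose that it is
unbounded, so that we are in the situation of \S4. Choose $L$ and $U_0$ as in
Proposition \ref{base}.

First, let us see that $r\geq1$. Otherwise $E$ is finite over $L$. Then there is
$c$ such that $\bR_c$ spans $E$ over $E^q$ for every $q$. Fix $q\geq4cp$. For almost
all $i$, the space $R_c$ of $X_i$ spans $K_i$ over $K_i^q$. Hence
\[
R_cR_c^{[q]}\cdots R_c^{[q^{j-1}]}\subseteq R_{2cq^{j-1}}
\]
spans $K_i$ over $K_i^{q^j}$ for all $j$. Put $a=\lfloor2cpM_i/q\rfloor+1$ and
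$Q=q^j/p$. For large $j$ we have $1+Qa-2cq^{j-1}M_i\geq nM_i+2$. So
$H^0((1+Qa)K_{X_i})$ spans $\omega_{K_i}^{1+Qa}$ over $K_i^{pQ}$. By Lemma
\ref{roots}(3), $M_i\leq a+1\leq M_i/2+2$. This contradicts $M_i\to\infty$.

With $y$ as in Lemma \ref{adm}(2), put $F=\kappa(y)\supseteq E$. Its transcendence
degree over $\kappa$ is at most $\trdeg(E/L)=r$ and at least
$\trdeg(K_i/\kappa_i)=r$. It follows that $x$ is a $p$-basis of $F$. Either $r=n$,
or $r\leq n-1$ and $(\mathrm{LU}_r)$ holds. Thus $F/\kappa$ is expanding by
Proposition \ref{limit}.

Put $V_{a,c}=\kappa\,\bH_{a,c}\subseteq\omega_F^a$. Properties (C1) and (C2) are clear.
Choose $w$ and $c_1$ with $wU_0\subseteq\bR_{c_1}$. Since $L$ contains a $p$-basis of
$\kappa$, we have $w\kappa\subseteq\kappa^q\,\bR_{c_1}$ for every $q$. Therefore
\[
C^e(wV_{1+qa,\,qc-c_1})\subseteq C^e(\kappa^q\,\bH_{1+qa,qc})\subseteq V_{1+a,c},
\]
and $V$ is a Cartier algebra. By Lemma \ref{roots}(2), $V_{a,n+1}\neq0$ for all $a$.
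So $\tau(V)=\infty$.

On the other hand, $\kappa\,\bS$ has a finite basis $s_1,\dots,s_\rho$ by Lemma
\ref{adm}(1). By Lemma \ref{roots}(1),
\[
\kappa\,\bR_q\subseteq\textstyle\sum_j\kappa[x]_{\leq nq}\,s_j^q,
\]
where the subscript bounds the degree. Since $\trdeg(\kappa(x)/\kappa)\leq r$, the
right-hand side has dimension $O(q^r)$. By \eqref{zeta}, there is a constant
$C_0$ with $\dim V_{a,c}\leq C_0c^r$ for all $a$ and all $c\geq1$. This is
impossible on an expanding field.
\end{proof}

\section{The proof of the main theorem}

We begin with the rigidity statement.

\begin{Proposition}\label{rigid}
Let $X$ be a smooth projective $n$-fold over an algebraically closed field $k'$,
and let $\Omega$ be an algebraic closure of $k'(t)$. Let
$\Omega\subseteq F\subseteq\Omega(X)$ be a field such that $\Omega(X)/F$ is finite
separable and $F/\Omega$ is expanding. Put
\[
G_a=\omega_F^a\cap\bigl(H^0(X,aK_X)\otimes\Omega\bigr).
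\]
If some $G_m$ with $m\geq1$ is birational for $F/\Omega$, then $F$ is generated over
$\Omega$ by a subfield of $k'(X)$.
\end{Proposition}

\begin{proof}
For $0\neq\eta\in H^0(aK_X)\otimes\Omega$, let $h(\eta)$ be the Weil height, relative
to $k'(t)$, of its projective coordinates in a $k'$-basis. Then
\[
h(\eta\eta')\leq h(\eta)+h(\eta'),\qquad h(C^e\eta)\leq h(\eta)/q
\quad\text{if }C^e\eta\neq0.
\]
The Cartier operators of $F$ and $\Omega(X)$ are compatible, since these fields
have a common $p$-basis.

Choose $s_0,\dots,s_n\in G_m$ such that the $x_j=s_j/s_0$ form a $p$-basis. Then
$s_0^{n+1}dx\in G_{1+(n+1)m}$, so $G_a\neq0$ for all large $a$. Put
\[
\mu=\inf\{h(\eta)/a\mid a\geq1,\ 0\neq\eta\in G_a\}.
\]
Choose $h_0>(m+1)\mu$ exceeding the heights of $s_0$, of $s_0^{n+1}dx$ and of a
basis of $G_m$. The spaces
\[
V_{a,c}=s_0^{-c}\cdot\Omega\,\{\eta\in G_{a+cm}\mid h(\eta)\leq ch_0\}
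\]
form a Cartier algebra on $F/\Omega$, with $w=1$ and $c_1=0$. By the definition of
$\mu$, we have $s<\tau(V)$ whenever $h_0/(s+m)>\mu$.

Fix a normal projective model $W$ of $F$. Fix also a very ample effective divisor
$A$ on $W$ such that $x_j\in H^0(A)$ for all $j$, and
$G_\nu\subseteq H^0(\nu A)\,dx^\nu$ for all $\nu$.

Given $\epsilon>0$, choose a rational $s\geq1$ such that $\mu'=h_0/(s+m)$ lies in
$(\mu,\mu+\epsilon)$. Let $G'_\nu$ be the span of the elements of $G_\nu$ of height at
most $\mu'\nu$. These spaces form a graded linear series, birational in all large
degrees. Since $G'_{(s+m)c}=s_0^cV_{sc,c}$, its volume is at least
\[
(\delta s/(s+m))^n\geq(\delta/(m+1))^n,
\]
where $\delta$ is the expansion constant of $F/\Omega$.

By Proposition \ref{siu}, there is an integer $a\geq1$, independent of $\epsilon$, with
the following property: for each large $q$, there is $\xi\neq0$ such that
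\[
\xi\,H^0((n+1)qA)\subseteq G'_{1+qa}.
\]
Choose $J$ with $\eta=C^e(\xi x^J)\neq0$. For $f\in H^0(A)$, we have
$f\eta=C^e(\xi x^Jf^q)$. Thus, for large $q$, the space $\eta H^0(A)$ lies in
\[
G(\epsilon)=\Omega\,\{\eta'\in G_{1+a}\mid h(\eta')\leq(\mu+\epsilon)a\}.
\]
In particular, $G(\epsilon)$ is birational and $\mu(1+a)\leq(\mu+\epsilon)a$. Letting
$\epsilon\to0$, we get $\mu=0$.

The finite-dimensional spaces $G(\epsilon)$ stabilize as $\epsilon\to0$. The stable
space has bases of arbitrarily small height, so its Pl\"ucker point has height
zero. It is therefore defined over $k'$, and its ratios generate $F$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
By Theorem \ref{C}, it suffices to prove (1). For a fixed $Y$, there are only
finitely many separably dominant maps $X\dashrightarrow Y$ (\cite{DM}; see also
\cite[Theorem 6.1]{IM}). So it is enough to bound the number of birational classes
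of targets of a fixed dimension $n\geq1$.

By de Jong's separable alterations \cite{dJ}, we may assume that $X$ is smooth and
projective. Extending $k$ and taking a generic linear section, we may also assume
that $\dim X=n$. Indeed, all the given maps remain separably dominant on this
section, and birational equivalence descends between algebraically closed fields.

\smallskip\noindent\textbf{Claim.}
\emph{$M(Y)$ is bounded for the targets with $\vol(K_Y)\geq\epsilon$.}
\smallskip

Let $d=[k(X):k(Y)]$, and let $f:X'\to Y$ be the projection from the normalized
graph. The spaces
\[
G_\nu=H^0(X',\nu f^*K_Y)\subseteq H^0(X,\nu K_X)
\]
are birational on $X$ for large $\nu$, and form a series of volume
$d\vol(K_Y)\geq\epsilon$. In particular, $d\leq\vol(K_X)/\epsilon$.

Fix a very ample effective divisor $A$ on $X$ with $A-K_X$ effective. Then
$H^0(A)$ contains $1$ and a $p$-basis, and $H^0(dA)$ spans $k(X)$ over $k(Y)$. Hence
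$H^0((n+d)pqA)$ spans $k(X)$ over $k(Y)^{pq}$. By Proposition \ref{siu}, there is
$a$, depending only on $X$ and $\epsilon$, such that $G_{1+qa}$ spans
$\omega_{k(X)}^{1+qa}$ over $k(Y)^{pq}$ for large $q$. The trace $k(X)\to k(Y)$ is
surjective and $k(Y)$-linear, and it sends $G_\nu$ to $H^0(Y,\nu K_Y)$. By Lemma
\ref{roots}(3), $M(Y)\leq a+1$. This proves the claim.

\smallskip
By Lemma \ref{roots}(2), there is $m$ such that $|mK_Y|$ is birational for all these
targets. Suppose that they give infinitely many distinct subfields
$F_i=k(Y_i)\subseteq k(X)$. We may assume that $h^0(mK_{Y_i})$ is constant. Choose
bases $s_{0,i},s_{1,i},\dots$ of $H^0(mK_{Y_i})$ such that the first $n$ ratios
$s_{j,i}/s_{0,i}$ form a $p$-basis $x_i$. Let $y_i$ be the tuple in $F_i$ consisting of
all these ratios and of $s_{0,i}/dx_i^m$.

Let $\bk$ be the ultrapower of $k$. The $s_{j,i}$ define elements $s_j$ of
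$H^0(X,mK_X)\otimes\bk$, so the tuple $y$ lies in $\bk(X)$. The field $F=\bk(y)$
contains the $p$-basis $x$ of $\bk(X)$. Hence $\bk(X)/F$ is finite separable. By
Proposition \ref{limit} with $r=n$, the extension $F/\bk$ is expanding. Moreover, the
$s_j$ lie in $\omega_F^m$. Their ratios generate $F$: both $F$ and the subfield they
generate have degree $[F_i:k(x_i)]$ over $\bk(x)$ for almost all $i$, by the first
paragraph of the proof of Proposition \ref{limit}.

Choose an algebraically closed field $k\subseteq\Omega\subseteq\bk$, of least
transcendence degree over $k$, such that $F=\bk F'$ for a field
$\Omega\subseteq F'\subseteq\Omega(X)$. This transcendence degree is finite. The
extension $F'/\Omega$ is expanding, since Cartier algebras extend to $\bk$. By linear
disjointness, $\omega_{F'}^m\cap(H^0(mK_X)\otimes\Omega)$ is birational. If
$\Omega\neq k$, we apply Proposition \ref{rigid} to an algebraically closed field
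$k'\supseteq k$ with $\trdeg(\Omega/k')=1$, and contradict the choice of $\Omega$.

Thus $F=\bk F'$ with $F'\subseteq k(X)$. The tuple $y$ and a finite set of generators
of $F'$ are rational functions of each other over $\bk$. Hence $F_i=F'$ for almost all
$i$, although the $F_i$ are distinct.
\end{proof}

\appendix
\section{Graded linear series}

We record two standard facts. A graded linear series on a projective variety $Z$ is
a graded subalgebra $\bigoplus G_\nu\subseteq\bigoplus H^0(Z,\nu A)$, where $A$ is a
Cartier divisor. The first fact is Fujita approximation. See \cite{KK,LM}, and
\cite{Cut} for arbitrary ground fields.

\begin{Proposition}\label{fujita}
Let $Z$ have dimension $d$ over a field, and let $G_\nu$ be birational for all large
$\nu$. Then the following limits exist, are positive, and are equal:
\[
\vol(G)=\lim_\nu\frac{\dim G_\nu}{\nu^d/d!}=\lim_\nu\frac{P_{G_\nu}^d}{\nu^d}.
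\]
\end{Proposition}

\begin{Proposition}\label{siu}
Assume in addition that the ground field is algebraically closed, that $d\geq1$, and
that $A$ is very ample and effective. For each $\epsilon>0$ there is $\beta>0$,
depending only on $(Z,A,\epsilon)$, with the following property. If
$\vol(G)\geq\epsilon$, then for every large $\nu$ there is $g\neq0$ with
$g\,H^0(\lfloor\beta\nu\rfloor A)\subseteq G_\nu$.
\end{Proposition}

\begin{proof}
Choose $\nu_0$ such that $G_{\nu_0}$ is birational and $P=P_{G_{\nu_0}}$ satisfies
$P^d\geq\epsilon\nu_0^d/2$. Since $\nu_0A-P$ is effective, we have
$P^{d-1}\cdot A\leq\nu_0^{d-1}A^d$. Take a rational $\beta$ with
$0<2\beta<\epsilon/(2dA^d)$. By Siu's criterion \cite[Theorem 2.2.15]{Laz},
$P-2\beta\nu_0A$ is big. So, for large divisible $j$, the space $H^0(jP)$ contains a
nonzero multiple of $H^0(2\beta j\nu_0A)$. Now multiply by a conductor element and by
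a nonzero element of $G$ of bounded degree.
\end{proof}

\end{document}
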